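\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{ques}[lemma]{Question}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hM}{\hat M}

\title{Volumes of balls and Uryson width near the Euclidean threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If every unit ball in a closed Riemannian $n$-manifold has at most $1/40$ of the volume of the Euclidean unit ball, then the Uryson $(n-1)$-width is at most $C\sqrt n\log n$. The volume threshold is optimal up to the factor $40$, and the width bound is optimal up to the factor $C\log n$. For Gaussian volumes on orientable manifolds of dimension at least $3$, we reach the exact Euclidean threshold.
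\end{abstract}

\maketitle

The Uryson width $UW_q(X)$ of a compact metric space is the infimum of the numbers $W$ for which $X$ has a continuous map to a $q$-dimensional simplicial complex with all fibers of diameter at most $W$. Guth \cite{Gu2}, building on \cite{Gu1}, proved that a closed Riemannian manifold $M^n$ whose balls of radius $R$ have volume at most $\epsilon_nR^n$ satisfies $UW_{n-1}(M)\le R$.

How small do the balls really have to be? Write $\omega_n$ for the volume of the Euclidean unit ball. In a huge flat torus, the balls of radius $R$ have volume $\omega_nR^n$, and the width is huge. Gromov \cite{Gr3} conjectured that large manifolds always contain balls of at least Euclidean volume. So one expects that any threshold below $\omega_nR^n$ forces some bound on the width.

Guth's theorem was extended to metric spaces by Liokumovich, Lishak, Nabutovsky and Rotman \cite{LLNR}, and Papasoglu \cite{Pa} found a short proof. The best threshold that we know in the literature is due to Nabutovsky \cite{N}: if all balls of radius $R$ have volume less than $2R^n/n!$, then $UW_{n-1}(M)\le2R$. This misses $\omega_n$ by a factor of order $(2\pi n/e)^{n/2}$. We bring that factor down to an absolute constant. Throughout the paper, manifolds are connected, and $C$ and $c$ denote positive constants that do not depend on $n$.

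\begin{thm}\label{main}
Let $M^n$ be a closed Riemannian manifold, $n\ge2$. Suppose that for one radius $R$, every ball of radius $R$ has volume at most $\frac1{40}\omega_nR^n$. Then
$$UW_{n-1}(M)\le C\sqrt n\,(\log n)\,R.$$
\end{thm}

Round spheres show that the factor $\sqrt n$ is necessary (Section \ref{secopen}).

Here is a more precise version. Let $\hM$ be $M$ if $M$ is orientable, and the orientation double cover of $M$ otherwise. For $0<\delta\le n$, put
$$L(n,\delta)=\sqrt{\frac n\delta}\left(\log\frac{en}\delta+\frac1{\sqrt\delta}\right).$$

\begin{thm}\label{precise}
Let $M^n$ be a closed Riemannian manifold, $n\ge3$, and let $0<\delta\le n$. If every ball of radius $R$ in $\hM$ has volume at most
$$e^{-\delta}\,\frac{n-2}{2en}\,\omega_nR^n,$$
then $UW_{n-1}(M)\le CL(n,\delta)R$.
\end{thm}

For orientable manifolds, the factor $40$ thus becomes $2e+o(1)$ as $n\to\infty$. Passing to $\hM$ at most doubles the volumes of balls, so Theorem \ref{main} for $n\ge3$ follows by taking $\delta=1/5$. For $n=2$ it is contained in Nabutovsky's theorem. At the other end of the range of $\delta$ we get back Guth's statement, with a much larger $\epsilon_n$.

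\begin{corollary}
If every ball of radius $R$ in a closed Riemannian manifold $M^n$, $n\ge3$, has volume at most $c^n\omega_nR^n$, then $UW_{n-1}(M)\le R$.
\end{corollary}

\begin{proof}
We have $L(n,n)\le2$. Apply Theorem \ref{precise} with $\delta=n$ and radius $R/2C$, where we may assume $C\ge1$.
\end{proof}

We are not able to replace $1/40$ by $1-\delta$. We do reach the exact threshold when the characteristic function of the ball is replaced by a Gaussian.

\begin{thm}\label{gauss}
Let $M^n$ be a closed Riemannian manifold, $n\ge3$, and let $0<\delta\le n$. Suppose that for one $\tau>0$ and all $x\in\hM$,
$$\int_{\hM}e^{-d(x,y)^2/2\tau}\,dy\le e^{-\delta}(2\pi\tau)^{n/2}.$$
Then $UW_{n-1}(M)\le CL(n,\delta)\sqrt{n\tau}$.
\end{thm}

Two recent results are related to these theorems. Chodosh and Vikman \cite{CV} proved sharp lower bounds for the areas of balls in universal covers of surfaces. The preprint \cite{O} bounds $UW_{n-2}$ under a positive lower bound on scalar curvature, which is the infinitesimal form of the hypothesis that balls are smaller than Euclidean. We use neither result.

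\subsection{A logarithmic Sobolev lemma for wide manifolds}

The new ingredient says that a manifold of large width carries a weight for which the Euclidean logarithmic Sobolev inequality nearly holds, on average over any partition of unity.

A \emph{scaled partition} of $\hM$ consists of a compact metric space $Z$ with a finite Borel measure $dz$, scales $\tau_z>0$ depending continuously on $z\in Z$, and functions $f_z(x)\ge0$, continuous on $Z\times\hM$. We require that $\int_Zf_z\,dz=1$ and that the functions $\sqrt{f_z}$ are uniformly Lipschitz. Let $\rho$ be a probability density on $\hM$ of finite entropy, meaning that $\int\rho\log\rho<\infty$. Put $P_z=\int f_z\rho$ and
$$W(f,\rho)=\int_Z\int_{\hM}f_z\rho\left[\log\frac{P_z}{f_z\rho}+\frac{\tau_z}2|\nabla\log f_z|^2-n-\frac n2\log(2\pi\tau_z)\right]dx\,dz.$$
On $\RR^n$ with $\rho$ constant, the inner integral is nonnegative, and it vanishes for Gaussians of variance $\tau_z$. This is the inequality of Stam and Gross, in the form used by Perelman \cite{Pe}.

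\begin{lemma}[Logarithmic Sobolev lemma]\label{key}
Let $M^n$ be a closed Riemannian manifold, $n\ge3$. Let $0<\delta\le n$ and $\tau>0$, and suppose that $UW_{n-1}(M)>CL(n,\delta)\sqrt{n\tau}$. Then there is a probability density $\rho$ on $\hM$, of finite entropy, such that $W(f,\rho)\ge-\delta$ for every scaled partition whose scales are at most $\tau$.
\end{lemma}

It is essential that one weight works for all scales, and that one partition may mix different scales.

Here is the intuition. Map $M$ into the space of probability densities by sending each point to a tiny Gaussian. Now repeatedly replace each member of this $n$-parameter family by an average of its neighbors. Entropy is concave, and it gains from each of the $n$ directions of the family. The variance of a fixed function gains from only one direction, by Bessel's inequality. So as long as the family stays $n$-dimensional, its members gain entropy at the Euclidean rate and remain localized. If the logarithmic Sobolev inequality fails, there is no room for this entropy, and the family has to collapse to dimension $n-1$. We will not construct this flow. We write down inequalities that it would preserve, and apply Morse theory to the set that they define.

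\subsection{Background on the method}

Mapping a manifold into a space of measures goes back to Gromov's smoothing technique \cite{Gr1} and to Besson, Courtois and Gallot \cite{BCG}. Following variances along a martingale of measures is the idea of Eldan's stochastic localization \cite{E}. That partial convexity bounds the dimension of a homotopy type is the argument of Andreotti and Frankel \cite{AF}, used in Riemannian geometry by Sha \cite{S} and Wu \cite{Wu}, and along mean curvature flow by White \cite{Wh}. Our barrier condition is modeled on the one of Ambrosio and Soner \cite{AS} for mean curvature flow in higher codimension. The passage from a homotopy to a width bound is classical obstruction theory with control on distances. Theorem \ref{gauss} follows from Lemma \ref{key} by Herbst's argument (see \cite{L}) combined with Sinkhorn's scaling of a positive kernel.

\subsection{Outline of the paper}

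Section \ref{secmain} deduces Theorems \ref{precise} and \ref{gauss} from Lemma \ref{key}. Sections \ref{secmorse} and \ref{sectop} contain two topological tools, and Section \ref{seckey} uses them to prove Lemma \ref{key}. Section \ref{secopen} gives examples and open problems.

\section{The proof of the main theorem}\label{secmain}

In this section all integrals in $x$ and $y$ are over $\hM$, and $d=d(x,y)$. Gradients are taken in $x$. If $p_z$ is any probability density, then Jensen's inequality gives $\int f_z\rho\log\frac{P_z}{f_z\rho}\le\int f_z\rho\log\frac1{p_z}$. Therefore $W(f,\rho)\le\int w\rho$, where
\begin{equation}\label{defw}
w(x)=\int_Zf_z\left[\log\frac1{p_z}+\frac{\tau_z}2|\nabla\log f_z|^2-n-\frac n2\log(2\pi\tau_z)\right]dz.
\end{equation}
We will also use that $L(n,\delta/2)\le3L(n,\delta)$.

\begin{proof}[Proof of Theorem \ref{precise}]
Rescale so that $R=1$, and put $\tau_1=2e/n$. By Lemma \ref{key}, it is enough to find, for each probability density $\rho$, a scaled partition with scales at most $\tau_1$ and densities $p_z$ such that $\int w\rho<-\delta/2$.

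We build the partition from the truncated Gaussians
$$k_\tau(x,y)=(2\pi\tau)^{-n/2}e^{-d^2/2\tau}\chi(d)^2,\qquad\chi(d)=\max(1-d^n,0).$$
We start at the scale $\tau_1$ and work downwards, letting $b(x,\tau)$ record the part of the point $x$ that is still uncovered. Put $\lambda=\frac12e^{1+\delta}$, and write a dot for $\tau\partial_\tau$. Define $b$ for $0<\tau\le\tau_1$ by
\begin{equation}\label{ode}
\dot b=\lambda bh,\qquad h(x,\tau)=\int k_\tau(x,y)b(y,\tau)\,dy,\qquad b(x,\tau_1)=1.
\end{equation}
This is an ordinary differential equation in $C(\hM)$. Its solution satisfies $0<b\le1$, so it exists for all $\tau\in(0,\tau_1]$. Since the cut locus of a point has measure zero, $h$ and $b$ are $C^1$ in $x$.

As $\tau\to0$, $b$ decreases to a function $b_0$. We claim that $b_0=0$ almost everywhere. At a Lebesgue point of $b_0$ we have $\liminf_{\tau\to0}h(x,\tau)\ge b_0(x)$. If $b_0(x)$ were positive, then $\int_0^{\tau_1}h\,d\tau/\tau$ would diverge, and (\ref{ode}) would give $b_0(x)=0$. This proves the claim. So we can fix $\tau_0>0$ such that $\beta=b(\cdot,\tau_0)$ satisfies
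\begin{equation}\label{beta}
(1+\delta)\int\beta\rho<\delta/4.
\end{equation}

The main part of the partition is indexed by $z=(y,\tau)\in\hM\times[\tau_0,\tau_1]$, with measure $dy\,d\tau/\tau$ and scale $\tau_z=\tau$. We set
$$f_z(x)=\lambda\,b(x,\tau)\,b(y,\tau)\,k_\tau(x,y),\qquad p_z(x)=\frac{b(x,\tau)k_\tau(x,y)}{h(y,\tau)}.$$
Each $p_z$ is a probability density, because $k_\tau$ is symmetric. Also $\int f_z\,dy=\dot b$, so these functions add up to $1-\beta$. We estimate their contribution to $w(x)$, starting with the gradient term.

Let $\xi=\nabla\log b$. Then $\dot\xi=\lambda\nabla h$, and so
\begin{align*}
\int f_z|\nabla\log f_z|^2dy&=\int f_z|\nabla\log k_\tau|^2dy+2\lambda b\,\xi\cdot\nabla h+\lambda bh|\xi|^2\\
&=\int f_z|\nabla\log k_\tau|^2dy+\tau\partial_\tau(b|\xi|^2).
\end{align*}
Since $\xi=0$ at $\tau_1$, integration by parts gives $\int_{\tau_0}^{\tau_1}\tau\,\partial_\tau(b|\xi|^2)\,d\tau\le0$. So the last term can be dropped. Next, for almost every $y$ with $d<1$,
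$$\frac\tau2|\nabla\log k_\tau|^2=\frac{d^2}{2\tau}+2d\frac{|\chi'|}\chi+2\tau\frac{\chi'^2}{\chi^2}.$$
Put $\psi=2d\chi|\chi'|+2\tau\chi'^2-2\chi^2\log\chi\ge0$. The contribution to $w(x)$ is then at most
\begin{equation}\label{contrib}
\int_{\tau_0}^{\tau_1}\!\!\int f_z\left[\frac{d^2}\tau-n+\log h(y,\tau)-\log b(x,\tau)+\frac\psi{\chi^2}\right]dy\,\frac{d\tau}\tau.
\end{equation}
Differentiating $f_z$ in $\tau$, we find
$$f_z\left(\frac{d^2}\tau-n\right)=2\dot f_z-2\lambda f_z\big(h(x,\tau)+h(y,\tau)\big)\le2\dot f_z-2\lambda f_z\,h(y,\tau).$$
We also have $\log h-2\lambda h\le-1-\log2\lambda$, and
$$\int_{\tau_0}^{\tau_1}\dot b\,(-1-\log2\lambda-\log b)\frac{d\tau}\tau=-(1-\beta)\log2\lambda+\beta\log\beta.$$
Using $b\le1$ in the remaining terms, we see that (\ref{contrib}) is at most
\begin{equation}\label{contrib2}
-(1-\beta)\log2\lambda+\lambda\int_{B(x,1)}\left[2k_{\tau_1}+\int_0^\infty(2\pi\tau)^{-n/2}e^{-d^2/2\tau}\psi\,\frac{d\tau}\tau\right]dy.
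\end{equation}

We bound the bracket pointwise. Write $v=d^n$. Since $-\chi\log\chi\le1-\chi$, we have $\psi\le2(n+1)v(1-v)+2\tau n^2v^2/d^2$. The two integrals that we need are
$$\int_0^\infty\frac{e^{-d^2/2\tau}}{(2\pi\tau)^{n/2}}\frac{d\tau}\tau=\frac2{n\omega_nv},\qquad\int_0^\infty\frac{e^{-d^2/2\tau}}{(2\pi\tau)^{n/2}}\,d\tau=\frac{2d^2}{n(n-2)\omega_nv}.$$
From $\omega_n\le(2\pi e/n)^{n/2}$ we get $2\omega_nk_{\tau_1}\le2^{1-n/2}(1-v)\le\frac4n(1-v)$. So the bracket is at most
$$\frac4{\omega_n}\left[\Big(1+\frac2n\Big)(1-v)+\frac n{n-2}\,v\right]\le\frac{4n}{(n-2)\omega_n}.$$
By the hypothesis on the volume of $B(x,1)$ and the choice of $\lambda$, (\ref{contrib2}) is at most
\begin{equation}\label{contrib3}
-(1-\beta)(1+\delta)+1=-\delta+(1+\delta)\beta(x).
\end{equation}

It remains to cover the leftover $\beta$, which we do at a tiny scale $\sigma$. Let $\gamma=(2\pi\sigma)^{-n/2}e^{-d^2/2\sigma}$ and $\Gamma(x)=\int\gamma\,dy$. Add to $Z$ a copy of $\hM$ with measure $dy$ and scale $\sigma$, and set $f_y(x)=\beta(x)\gamma/\Gamma(x)$ and $p_y(x)=\gamma/\Gamma(y)$. Now the total is $1$. The vector $\nabla\log\Gamma$ is the mean of $\nabla\log\gamma$ for the probability measure $\gamma\,dy/\Gamma(x)$. Therefore the new functions contribute at most
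$$\beta\int\frac\gamma{\Gamma(x)}\left[\frac{d^2}\sigma-n+\log\Gamma(y)\right]dy+\frac{\sigma|\nabla\beta|^2}{2\beta},$$
which tends to $0$ uniformly as $\sigma\to0$. By (\ref{beta}) and (\ref{contrib3}), $\int w\rho<-\delta/2$ for small $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
If the conclusion fails, Lemma \ref{key} gives a density $\rho$ with $W(f,\rho)\ge-\delta/2$ for all scaled partitions with scales at most $\tau$. For $0<t\le\tau$ there is a positive Lipschitz function $a_t$ with
$$a_t(x)\int e^{-d^2/2t}a_t(y)\rho(y)\,dy=1.$$
To see this, apply Schauder's theorem to $\phi\mapsto-\log\int e^{\phi(y)-d^2/2t}\rho(y)\,dy$, acting on functions with Lipschitz constant at most $\operatorname{diam}(\hM)/t$ modulo constants, and multiply $e^\phi$ by a constant.

Put $f_y(x)=a_t(x)a_t(y)e^{-d^2/2t}$. With the measure $\rho(y)dy$ and the scale $t$, this is a scaled partition, and $P_y=1$. Let $\EE$ denote the mean for the probability measure $f_y(x)\rho(x)\rho(y)\,dx\,dy$, both of whose marginals are $\rho$. Define
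$$S(t)=-\int\rho\log\rho-\frac n2\log(2\pi t)+\min_a\left[\log\iint a(x)a(y)e^{-d^2/2t}\rho(x)\rho(y)-2\int\rho\log a\right],$$
where $a$ runs over positive continuous functions. By Jensen's inequality the minimum is attained at $a_t$. The function $S$ is locally Lipschitz, and wherever it is differentiable, $2tS'=\EE d^2/t-n$. As in the last proof, $\EE|\nabla\log f_y|^2\le\EE d^2/t^2$. Hence
\begin{equation}\label{herbst}
-\delta/2\le W(f,\rho)\le S+\EE d^2/t-n=S+2tS'.
\end{equation}

Cut $\hM$ into $N=O(t^{-n/2})$ sets $U$ of diameter at most $\sqrt t$. Jensen's inequality for the measure $\sum_U1_{U\times U}\,\rho(x)\rho(y)/\rho(U)$ shows that the minimum above is at least $-\frac12-\log N$. So $S$ is bounded below as $t\to0$. Integrating (\ref{herbst}) in the form $(\sqrt t\,S)'\ge-\delta/(4\sqrt t)$, we get $S(\tau)\ge-\delta/2$. On the other hand, for $t=\tau$, Jensen's inequality and the hypothesis give
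$$S(\tau)=\EE\log\frac{(2\pi\tau)^{-n/2}e^{-d^2/2\tau}}{f_y(x)\rho(x)}\le-\delta.$$
This is a contradiction.
\end{proof}

\section{A Morse lemma for moving barriers}\label{secmorse}

Let $D\subset\RR^N$ be compact, and let $s$ be the coordinate on an interval $I=[s_0,s_1]$. Suppose that each point of $D\times I$ is given an inner product on $\RR^N$, depending continuously on the point. We say that a function $G$ satisfies the \emph{barrier condition} at a point if
\begin{equation}\label{barrier}
\frac12\sum_{i=1}^n\nabla^2G(v_i,v_i)>\partial_sG
\end{equation}
there, for all orthonormal $v_1,\dots,v_n\in\RR^N$. Here $\nabla^2$ is the ordinary second derivative, which does not involve the inner product.

\begin{lemma}\label{morse}
Let $\cG$ be a family of smooth functions on a neighborhood of $D\times I$, compact in the $C^2$ topology, and let $F=\max_{G\in\cG}G$. Assume the following.

1. $F>0$ on $\partial D\times I$ and on $D\times\{s_1\}$.

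2. If $G\in\cG$ and $G=F=0$ at a point, then $G$ satisfies the barrier condition there.

Then for every $s_*\in(s_0,s_1)$ and $\eta>0$ there is a set $X$, homotopy equivalent to a finite simplicial complex of dimension at most $n-1$, with
$$\{F\le0,\ s=s_*\}\subset X\subset\{F<\eta\}.$$
If a linear involution of $\RR^N$ preserves $D$ and $\cG$, then $X$ can be taken invariant, and the homotopy equivalence equivariant for a simplicial involution.
\end{lemma}

\begin{proof}
By compactness we may decrease $\eta$ so that $F>\eta$ on the sets in assumption 1, and so that (\ref{barrier}) holds with a fixed positive margin whenever $F\le\eta$ and $G\ge-\eta$. Choose $G_1,\dots,G_m\in\cG$ with $\max G_j\ge F-\eta/4$, and put $H=K^{-1}\log\sum_je^{KG_j}$. For large $K$ we have $|H-F|\le\eta/4$. With the weights $\lambda_j=e^{K(G_j-H)}$, which add up to $1$,
$$\partial_sH=\sum\lambda_j\partial_sG_j,\qquad\nabla^2H\ge\sum\lambda_j\nabla^2G_j.$$
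Where $\eta/4\le H\le3\eta/4$, we have $F\le\eta$, and the functions with $G_j<-\eta$ have weight at most $e^{-K\eta}$. So for large $K$, the function $H$ satisfies the barrier condition on this set. Fix such a $K$ and a regular value $\alpha\in(\eta/4,3\eta/4)$ of $H$.

For small $\gamma>0$, consider the function
$$B=-s+\frac\gamma{\alpha-H}\qquad\text{on }\{H<\alpha\}.$$
Let $X=\{B\le-s'\}$, where $s_0<s'<(s_0+s_*)/2$ and $-s'$ is a regular value of $B$. Then $X$ is a compact manifold with boundary in the interior of $D\times I$. It lies in $\{F<\eta\}$, and for small $\gamma$ it contains $\{F\le0,\ s=s_*\}$.

We claim that for small $\gamma$, the Hessian of $B$ at a critical point in $X$ is never nonpositive on an $n$-dimensional subspace of $\RR^{N+1}$. At a critical point, $\gamma\,dH=(\alpha-H)^2ds$, so $\alpha-H=O(\sqrt\gamma)$. The Hessian of $B$ is a positive multiple of
$$\nabla^2H+\frac{2\,dH\otimes dH}{\alpha-H}.$$
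Suppose that the claim fails for a sequence $\gamma\to0$, and pass to a limit of the points and the subspaces. We get a point where $H=\alpha$ and $dH$ is a nonnegative multiple of $ds$. We also get an $n$-dimensional subspace $V$ on which $dH=0$ and $\nabla^2H\le0$. Since $\alpha$ is a regular value, $\partial_sH>0$, and so $V\subset\RR^N$. This contradicts the barrier condition for $H$, and the claim follows.

A $C^2$-small perturbation of $B$ in the interior of $X$ is therefore a Morse function with all indices at most $n-1$. So $X$ is built from handles of index at most $n-1$. If there is an involution, we choose the set $\{G_j\}$ invariant, so that $B$ is invariant. Invariant Morse functions are dense among invariant functions, and they give equivariant handle decompositions \cite{Wa}. This proves the last statement.
\end{proof}

\section{From a homotopy to a bound on the width}\label{sectop}

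The homotopy supplied by Lemma \ref{morse} may move points very far. The next lemma shows that this does no harm when $n\ge3$. If $M$ is not orientable, let $\iota$ be the deck transformation of $\hM$. If $M$ is orientable, all references to $\iota$ and to equivariance should be ignored.

\begin{lemma}\label{top}
Let $M^n$ be a closed Riemannian manifold, $n\ge3$. Take a triangulation of $M\times[0,1]$ and lift it to $\hM\times[0,1]$. Suppose that each vertex $v$ of the lift is assigned a point $\hat y(v)\in\hM$, equivariantly, and let $y(v)$ be its image in $M$. Assume the following.

1. Adjacent vertices are assigned points at distance at most $r$.

2. On $\hM\times\{0\}$, we have $\hat y(v)=v$, and the simplices have diameter at most $r$.

3. Every $n$-simplex in $\hM\times\{1\}$ has two vertices with the same value of $y$.

Then $UW_{n-1}(M)\le8r$.
\end{lemma}

\begin{proof}
Let $A\subset M$ be the set of values of $y$, and let $Y$ be the $(n-1)$-skeleton of the abstract simplex with vertex set $A$. The subcomplex of $Y$ spanned by any nonempty subset of $A$ is $(n-2)$-connected. Since $n\ge3$, the Hurewicz theorem identifies its group $\pi_{n-1}$ with its group of simplicial $(n-1)$-cycles.

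Triangulate $M$ as $M\times\{0\}$, and let $\phi$ be the inclusion of its $(n-1)$-skeleton in $Y$. Orient $\hM$. To each $n$-simplex $\sigma$ of $\hM$, positively oriented, we attach the obstruction $o(\sigma)=\phi_*(\partial\sigma)$, an $(n-1)$-cycle in $Y$. Note that $o(\iota\sigma)=-o(\sigma)$. We will change $\phi$ until all obstructions vanish.

Let $\zeta$ be an $(n-1)$-cycle in $Y$, and take a generic path in $\hM$ from the interior of $\sigma$ to the interior of $\sigma'$. On the image in $M$ of each $(n-1)$-face crossed by the path, we can add to $\phi$ a sphere representing $\pm\zeta$, using only the vertices of that face and of $\zeta$. With the right signs, this subtracts $\zeta$ from $o(\sigma)$ and adds it to $o(\sigma')$. It makes the opposite changes at $\iota\sigma$ and $\iota\sigma'$, and no others. We call this pushing $\zeta$ from $\sigma$ to $\sigma'$.

Orient $\hM\times[0,1]$ so that the boundary orientation of $\hM\times\{0\}$ is opposite to the orientation of $\hM$. For each $(n+1)$-simplex $\kappa$, choose equivariantly an $n$-simplex $\sigma_\kappa$ of $\hM$ that contains $\hat y(v)$ for some vertex $v$ of $\kappa$. For an oriented $n$-simplex $e$, let $\zeta(e)$ be the cycle $y_*(\partial e)$ in $Y$. By assumption 3, $\zeta(e)=0$ if $e\subset\hM\times\{1\}$.

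From each $\iota$-orbit of the remaining $n$-simplices choose one simplex $e$, and orient it as a face of an $(n+1)$-simplex $\kappa$. If $e$ is also a face of $\kappa'$, push $\zeta(e)$ from $\sigma_\kappa$ to $\sigma_{\kappa'}$. If $e\subset\hM\times\{0\}$, push $\zeta(e)$ from $\sigma_\kappa$ to $e$, where it cancels the original obstruction. The total amount removed from $\sigma_\kappa$ on behalf of $\kappa$ is $y_*(\partial\partial\kappa)=0$. So all obstructions are now zero.

By assumption 1, we may choose the path for $e$ to stay within $2r$ of $\hat y(v)$, for a vertex $v$ of $e$. If this path meets a simplex $\sigma$, then every vertex of $\zeta(e)$ is within $4r$ of every point of the image of $\sigma$ in $M$. For an $n$-simplex $\sigma$ of $M$, let $Y_\sigma\subset Y$ be spanned by the points of $A$ that are within $4r$ of every point of $\sigma$. The new map $\phi$ sends $\partial\sigma$ into $Y_\sigma$ and is null-homotopic there. So it extends to a map $\phi:M\to Y$ with $\phi(\sigma)\subset Y_\sigma$. If $x\in\sigma$ and $x'\in\sigma'$ have the same image, then $Y_\sigma$ and $Y_{\sigma'}$ share a vertex, and $d(x,x')\le8r$.
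\end{proof}

\section{Proof of the logarithmic Sobolev lemma}\label{seckey}

Call a scaled partition \emph{simple} if $Z$ is a finite set with counting measure and the functions $f_z$ are smooth and positive. Most of the work goes into the following statement about a single partition.

\begin{prop}\label{one}
Let $n\ge3$ and $0<\delta\le n$. Suppose that $\hM$ has a simple scaled partition $f$, with scales at most $\tau$, such that $W(f,\rho)\le-\delta$ for all probability densities $\rho$ of finite entropy. Then $UW_{n-1}(M)\le CL(n,\delta)\sqrt{n\tau}$.
\end{prop}

\begin{proof}[Proof of Lemma \ref{key} from Proposition \ref{one}]
Consider the functions $w$ in (\ref{defw}) that come from simple partitions with scales at most $\tau$ and continuous positive densities $p_z$. They form a convex subset of $C(\hM)$, because we can take weighted unions of partitions. By Proposition \ref{one}, this set is disjoint from the open convex set of functions that are everywhere less than $-\delta$. The Hahn--Banach theorem gives a probability measure $\rho$ with $\int w\,d\rho\ge-\delta$ for all these $w$.

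Using the partition with one element, we see that $\int\log p\,d\rho$ is bounded above as $p$ runs over continuous positive densities. By the variational formula for entropy, $\rho$ has a density of finite entropy. Taking the infimum over the $p_z$, the same formula gives $W(f,\rho)\ge-\delta$ for simple $f$.

For a general scaled partition, cut $Z$ into finitely many small Borel pieces. On each piece, replace $\tau_z$ by its infimum and merge the $f_z$ into their integral. Then mix the resulting finite partition with a small multiple of the constant one. Since $|\nabla f|^2/f$ is convex and homogeneous in $f$, these operations do not increase the gradient term of $W$, and they change the other terms arbitrarily little. The functions are now positive and Lipschitz. We smooth them, keeping their sum equal to $1$ and their gradients bounded, and conclude by dominated convergence.
\end{proof}

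The rest of this section proves Proposition \ref{one}. The quantity $W$ is invariant under rescaling, so we assume that $\tau=1$. Replacing $f$ by the union of $f/2$ and $\iota^*f/2$, we may assume that $\iota$ permutes the pairs $(f_z,\tau_z)$.

We write $\EE$, $\Var$ and $\Cov$ for the mean, variance and covariance with respect to a density $\rho$. We write $\Var_z$ and $\Cov_z$ for those of the density $f_z\rho/P_z$. For functions $u$ and $v$, put
$$u_z=\frac{\EE(f_zu)}{P_z}-\EE u,\qquad\cE(u,v)=\sum_zP_z\Cov_z(u,v)=\Cov(u,v)-\sum_zP_zu_zv_z,$$
and $\cE(u)=\cE(u,u)$. We use a time parameter $t=e^s$, and we set
$$\theta_z=\frac{\tau_z}{t+\tau_z}\le\frac1{1+t},\qquad\vartheta=\sum_z\theta_zf_z,\qquad\Theta=\EE\vartheta,\qquad\epsilon=\frac\delta{15n},$$
$$\Phi(\rho,t)=W(f,\rho)+\frac n2\sum_zP_z\log\Big(1+\frac{\tau_z}t\Big).$$

\subsection{The initial family}

Let $\Lambda(\rho,t)$ be the largest eigenvalue of the covariance matrix of the functions $\sqrt{(\tau_z+t)/P_z}\,f_z$. Since $P_zu_z=\Cov(u,f_z)$, every $u$ satisfies
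\begin{equation}\label{Lambda}
\sum_zP_z(\tau_z+t)u_z^2\le\Lambda\Var u.
\end{equation}

\begin{lemma}\label{initial}
For all small $t$ there is an equivariant family of probability densities $\rho_x$, $x\in\hM$, uniformly bounded and continuous in $L^1$, such that $\rho_x$ is supported in $B(x,t^{1/3})$ and satisfies
$$\Phi>-\delta/4,\qquad\Lambda+\epsilon\Var d(\cdot,y)<t\quad\text{for all }y\in\hM.$$
\end{lemma}

\begin{proof}
Consider $J=\sum_z\tau_z\,df_z\otimes df_z/f_z$ as a field of symmetric operators. Let $A$ be obtained from $J$ by replacing each eigenvalue $j$ with $\max(j,1/e)$. Then $\log\det A\le\tr J-n$. Put $\zeta=e^{-\delta/4n}$. Take the Gaussian on $T_x\hM$ with covariance $\zeta tA(x)^{-1}$, condition it on the ball of radius $t^{1/3}$, and let $\rho_x$ be its image under $\exp_x$. The error terms below are uniform in $x$ and $y$ as $t\to0$.

By the definitions,
$$\Phi=-\EE\log\rho+\sum_z\big(P_z\log P_z-\EE f_z\log f_z\big)+\frac12\EE(\tr J-n)-\frac n2\sum_zP_z\log(2\pi et\theta_z).$$
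For $\rho=\rho_x$, the first sum over $z$ is $o(1)$, the $\theta_z$ tend to $1$, and
$$-\EE\log\rho=\frac n2\log(2\pi e\zeta t)-\frac12\log\det A(x)+o(1).$$
So $\Phi\ge\frac n2\log\zeta-o(1)=-\delta/8-o(1)$.

By Taylor's formula, $\Lambda/t$ tends to $\zeta$ times the largest eigenvalue of $A^{-1}J$ at $x$, and this eigenvalue is at most $1$. The Gaussian Poincar\'e inequality gives $\Var d(\cdot,y)\le(e+o(1))t$. Finally, $\zeta+e\epsilon<1$, because $1-\zeta\ge\delta/5n$.
\end{proof}

Fix such a small time $t_*=e^{s_*}<10^{-3}$. We now make the problem finite-dimensional. Cut $M$ into finitely many tiny Borel cells of positive volume, mark a point in each, and lift the cells and the marked points to $\hM$. A \emph{step function} is a function that is constant on each cell. Let $d_y(x)$ be the distance between the marked points of the cells of $x$ and $y$. From now on $\rho$ is a positive step function with integral $1$. Such functions form an open simplex in an affine space, which we identify with $\RR^N$ by placing the uniform density at the origin. Let
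$$\ell(y)=\EE d_y$$
be the mean distance from $y$ to $\rho$. It is a step function, and a convex combination of the functions $d_y$.

Replace each $\rho_x$ by its averages over the cells, and mix it with a small multiple of the uniform density. Take the cells and the multiple small enough. By compactness, the two strict inequalities of Lemma \ref{initial} still hold at time $t_*$, with $d_y$ in place of $d(\cdot,y)$. For the new $\rho_x$ at time $t_*$, we also have
\begin{equation}\label{initloc}
\EE\,d(x,\cdot)<1,\qquad\EE[(\ell-1)\vartheta]<0.
\end{equation}

\subsection{The barriers}

Let $s_0=s_*-1$, $s_1=\log(2n/\delta)$ and $\kappa=\delta/(4(s_1-s_0))$. Define $R(s)$ by $R(-\infty)=1$ and
$$R'(s)=2\sqrt{\frac{nt}{\epsilon(1+t)}}\left(1+\sqrt{\frac{\log(1+1/t)}\delta}\right).$$
We have $\int_{-\infty}^{s_1}\sqrt{t/(1+t)}\,ds\le2+s_1$, and the function $\sqrt{t\log(1+1/t)/(1+t)}$ is integrable over $s\in\RR$. Therefore
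\begin{equation}\label{radius}
R(s_1)\le C\sqrt n\,L(n,\delta).
\end{equation}

Let $\cG$ consist of the following functions of $(\rho,s)$:
\begin{align*}
G_1&=-\Phi-\delta/2+\kappa(s_1-s),\\
G_2&=\sum_zP_z(\tau_z+t)u_z^2+\epsilon\Cov(u,d_y)^2-t\Var u,\\
G_3&=\EE[(\ell-R(s))\vartheta],\\
G_4&=\kappa'e^{-s}-\rho(y).
\end{align*}
Here $y$ runs over the marked points, and $u$ runs over the step functions with $\int u=0$ and $\int u^2=1$. The constant $\kappa'>0$ is so small that $G_4<0$ at all the points $(\rho_x,s_*)$. The condition $G_1\le0$ bounds the entropy from below, $G_2\le0$ is a kind of Poincar\'e inequality, and $G_3\le0$ keeps $\rho$ localized.

Let $D$ be the simplex $\{\rho\ge\kappa'e^{-s_1}/2\}$, and let $F=\max_{G\in\cG}G$. By Lemma \ref{initial}, (\ref{Lambda}) and (\ref{initloc}), we have $F(\rho_x,s_*)\le0$. On $\partial D$ we have $G_4>0$ for some $y$. At $s=s_1$ the hypothesis gives $\Phi\le-\delta+n/2t=-3\delta/4$, so $G_1>0$. This verifies assumption 1 of Lemma \ref{morse}.

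We write tangent vectors at $\rho$ in the form $\sigma\rho$, where $\sigma$ is a step function with $\EE\sigma=0$. Since the $f_z$ are positive, $\cE(u)>0$ for every nonconstant step function $u$. Fix $\lambda\in(0,1)$ with $(1-\lambda)n/2<\kappa$, and use the inner product $\cE/\lambda\Theta$.

\begin{lemma}\label{verify}
If $G\in\cG$ and $G=F=0$ at a point, then $G$ satisfies the barrier condition there.
\end{lemma}

\begin{proof}
Let $\sigma_1,\dots,\sigma_n$ be orthonormal, so that $\cE(\sigma_i,\sigma_j)=\lambda\Theta\delta_{ij}$. Write $[G]_\sigma$ for the coefficient of $h^2$ in $G((1+h\sigma)\rho,s)$. We have to prove that $\sum_i[G]_{\sigma_i}>\partial_sG$. For $G_4$ this is clear. Since all the functions $G_2$ are nonpositive at our point, every step function $u$ and every $y$ satisfy
\begin{equation}\label{poincare}
\sum_zP_z\tau_zu_z^2+\epsilon\Cov(u,d_y)^2\le t\,\cE(u).
\end{equation}

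\emph{The function $G_1$.} Up to terms that are affine in $\rho$, it equals $\int\rho\log\rho-\sum P_z\log P_z$. So $[G_1]_\sigma=\frac12\cE(\sigma)$, and
$$\sum_i[G_1]_{\sigma_i}=\frac n2\lambda\Theta>\frac n2\Theta-\kappa=\partial_sG_1.$$

\emph{The function $G_2$.} Adding a constant to $u$ does not change $G_2$, so assume that $\EE u=0$. Put $\gamma=\Cov(u,\sigma)$ and $c_z=\Cov_z(u,\sigma)$. For the density $(1+h\sigma)\rho$, the mean of $u$ becomes $h\gamma$, the number $P_z$ becomes $P_z(1+h\sigma_z)$, and $u_z$ becomes
$$u_z-h\gamma+\frac{hc_z}{1+h\sigma_z}.$$
From this we read off
$$[P_zu_z^2]_\sigma=P_z(c_z-\gamma)^2-2\gamma P_zu_z\sigma_z,\qquad[\Var u]_\sigma=-\gamma^2,$$
$$[\Cov(u,d_y)^2]_\sigma\ge-2\gamma\Cov(u,d_y)\Cov(\sigma,d_y).$$
As a quadratic form on step functions, $G_2$ is nonpositive and vanishes at $u$. So $u$ lies in its kernel, and pairing with $\sigma$ gives
$$\sum_zP_z(\tau_z+t)u_z\sigma_z+\epsilon\Cov(u,d_y)\Cov(\sigma,d_y)=t\gamma.$$
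Combining these formulas,
$$[G_2]_\sigma\ge\sum_zP_z(\tau_z+t)(c_z-\gamma)^2-t\gamma^2.$$
Now $\sum P_zc_z=\cE(u,\sigma)$ and $\sum P_z/(\tau_z+t)=(1-\Theta)/t$. Two applications of the Cauchy--Schwarz inequality give
$$[G_2]_\sigma\ge t\left(\frac{(\gamma-\cE(u,\sigma))^2}{1-\Theta}-\gamma^2\right)\ge-\frac t\Theta\,\cE(u,\sigma)^2.$$
By Bessel's inequality, $\sum_i[G_2]_{\sigma_i}\ge-\lambda t\,\cE(u)>-t\,\cE(u)=\partial_sG_2$.

\emph{The function $G_3$.} We begin with three estimates. First, $\theta_z\le\min(1,\tau_z/t)$, so (\ref{poincare}) gives
\begin{equation}\label{e1}
\EE[(u-\EE u)^2\vartheta]=\sum_zP_z\theta_z(\Var_zu+u_z^2)\le2\cE(u).
\end{equation}
Second, by convexity (\ref{poincare}) also holds with $\ell$ in place of $d_y$. Taking $u=\ell$, we get $\epsilon(\Var\ell)^2\le t\,\cE(\ell)$, and so
\begin{equation}\label{e2}
\cE(\ell)\le\Var\ell\le t/\epsilon.
\end{equation}
Third, the inequalities $G_1\le0$ and $W\le-\delta$ give $\sum P_z\log(1+\tau_z/t)\ge\delta/n$. The function $(1+1/x)\log(1+x)$ is increasing, so $\log(1+\tau_z/t)\le\theta_z(1+t)\log(1+1/t)$. Hence
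\begin{equation}\label{e3}
\Theta\ge\frac\delta{n(1+t)\log(1+1/t)}.
\end{equation}

The function $G_3$ is quadratic in $\rho$, and $[G_3]_\sigma=\int\Cov(\sigma,d_y)\,\sigma(y)\vartheta(y)\rho(y)\,dy$. Applying (\ref{poincare}) on the span of the $\sigma_i$, we get $\sum_i\Cov(\sigma_i,d_y)^2\le t\Theta/\epsilon$ for each $y$. By (\ref{e1}), $\sum_i\EE[\sigma_i^2\vartheta]\le2n\Theta$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{e4}
\sum_i[G_3]_{\sigma_i}\ge-\sqrt{\frac{t\Theta}\epsilon}\,\sqrt\Theta\,\sqrt{2n\Theta}\ge-\Theta\sqrt{\frac{2nt}{\epsilon(1+t)}}.
\end{equation}
Next, $\partial_s\theta_z=\theta_z^2-\theta_z$. Since $G_3=0$,
$$\partial_sG_3+\Theta R'=\EE\Big[(\ell-R)\sum_z\theta_z^2f_z\Big]\le\frac{\EE[\,|\ell-R|\,\vartheta]}{1+t}.$$
The equation $G_3=0$ also says that $R$ is the mean of $\ell$ for the weight $\vartheta\rho$. So (\ref{e1}) and (\ref{e2}) give $\EE[(\ell-R)^2\vartheta]\le2t/\epsilon$. Using (\ref{e3}), we get
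\begin{equation}\label{e5}
\partial_sG_3+\Theta R'\le\frac\Theta{1+t}\sqrt{\frac{2t}{\epsilon\Theta}}\le\Theta\sqrt{\frac{2nt\log(1+1/t)}{\epsilon\delta(1+t)}}.
\end{equation}
By the definition of $R'$, (\ref{e4}) and (\ref{e5}) give $\sum_i[G_3]_{\sigma_i}>\partial_sG_3$.
\end{proof}

\subsection{End of the proof}

Apply Lemma \ref{morse} with a small $\eta$ to get a set $X$. Write $R_1=R(s_1)\ge1$. Call $y\in\hM$ a \emph{center} of $(\rho,s)\in X$ if $\EE\,d(y,\cdot)<2R_1$. On $X$ we have $G_3<\eta$, while $\Theta$ has a positive lower bound that does not depend on $\eta$. Since the cells are tiny, it follows that every point of $X$ has a center if $\eta$ is small. By the triangle inequality, sufficiently close points of $X$ have all their centers within $5R_1$ of each other. By (\ref{initloc}), $x$ is a center of $(\rho_x,s_*)$.

The map $x\mapsto(\rho_x,s_*)$ sends $\hM$ equivariantly into $X$. By Lemma \ref{morse}, there is an equivariant homotopy $\Psi:\hM\times[0,1]\to X$ from this map to a composition $j\circ\pi$ of equivariant maps $\pi:\hM\to Y$ and $j:Y\to X$, where $Y$ is a finite complex of dimension at most $n-1$.

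Subdivide $Y$ finely. Then triangulate $M\times[0,1]$ so finely that $\Psi$ maps the lifted simplices to tiny sets, and that $\pi$ has an equivariant simplicial approximation $\pi'$ on $\hM\times\{1\}$. To a vertex $v$ in $\hM\times\{1\}$ we assign the point $j(\pi'(v))\in X$, and to any other vertex we assign $\Psi(v)$. Let $\hat y(v)$ be a center of the assigned point, chosen equivariantly. On $\hM\times\{0\}$ we choose $\hat y(v)=v$. On $\hM\times\{1\}$ we arrange that the image of $\hat y(v)$ in $M$ depends only on the orbit of $\pi'(v)$.

Since $\dim Y\le n-1$, the map $\pi'$ identifies two vertices of each $n$-simplex. So the assumptions of Lemma \ref{top} hold with $r=5R_1$, and $UW_{n-1}(M)\le40R_1$. Together with (\ref{radius}), this proves Proposition \ref{one}. \qed

\section{Examples and open problems}\label{secopen}

In a flat torus, every ball of radius $R$ has volume at most $\omega_nR^n$, and every Gaussian volume is at most $(2\pi\tau)^{n/2}$. By the Lebesgue covering lemma, flat tori can have arbitrarily large $(n-1)$-width. So the number $1/40$ in Theorem \ref{main} cannot be replaced by $1$, and Theorem \ref{gauss} fails for $\delta=0$.

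Next consider the round $n$-sphere of radius $a\ge R$. Its $(n-1)$-width is at least twice its filling radius \cite{Gr2}, and hence at least $\pi a/2$ by Katz's computation \cite{K}. Since $\sin x\le xe^{-x^2/6}$ on $[0,\pi]$, a ball of radius $R$ has volume at most
$$\left(2^{-n}+e^{-(n-1)R^2/24a^2}\right)\omega_nR^n.$$
For large $n$ and $a=\sqrt n\,R/10$, the hypothesis of Theorem \ref{main} holds. So the bound in that theorem cannot be improved beyond $c\sqrt n\,R$.

The sharp statement, which we have not proved, is the following.

\begin{ques}
Suppose that every unit ball in a closed Riemannian $n$-manifold has volume at most $(1-\delta)\omega_n$. Is its $(n-1)$-width bounded in terms of $n$ and $\delta$?
\end{ques}

The constant in Lemma \ref{key} is sharp. For orientable manifolds, all of our loss occurs in Section \ref{secmain}, where Gaussians are cut off to fit inside a ball. To avoid this, one would like a version of Lemma \ref{key} for the isoperimetric inequality, whose extremals are balls.

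\begin{ques}
Can $L(n,\delta)$ be replaced by $\sqrt{n/\delta}$ in Theorems \ref{precise} and \ref{gauss}? Does Theorem \ref{gauss} hold for $n=2$, or with $M$ in place of $\hM$?
\end{ques}

In the proof of Theorem \ref{gauss}, the assumption $n\ge3$ and the double cover are needed only for Lemma \ref{top}.

\end{document}
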